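\documentclass[a4paper,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\pig}{\overline{\pi}}
\newcommand{\ab}{{\rm ab}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\surj}{\twoheadrightarrow}
\DeclareMathOperator{\rH}{H}
\DeclareMathOperator{\rR}{R}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dlog}{dlog}
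\DeclareMathOperator{\divisor}{div}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newenvironment{pro}[1][Proof]{\par\noindent{\it #1:} }{\hfill $\square$\par\medskip}
\numberwithin{equation}{section}

\begin{document}

\title{On the absolute anabelian geometry of curves over $\bQ^\ab$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quotation}
\noindent\small {\bf Abstract} --- A hyperbolic curve of any genus over $\bQ^\ab$ is determined as a scheme by its fundamental group as an abstract profinite group, and every isomorphism of such groups is geometric. The same holds over many other infinite extensions of $\bQ$, among them the maximal abelian and the maximal nilpotent extension of any number field. The main step recognizes tame inertia in $\Gal_\bQ$ from its outer action on the geometric fundamental group of a single curve.
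\end{quotation}

\setcounter{tocdepth}{1}{\scriptsize\tableofcontents}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\subsection{The absolute anabelian conjecture}
Let $k$ be a subfield of $\Qb$ and let $X/k$ be a hyperbolic curve. We write $\pi_1(X/k)$ for the extension
\[ 1 \to \pig_1(X) \to \pi_1(X) \to \Gal_k \to 1 .\]
Given a second such curve $Y/k'$, an \textbf{isomorphism of extensions} is an isomorphism of profinite groups $\pi_1(X)\to\pi_1(Y)$ that maps $\pig_1(X)$ onto $\pig_1(Y)$. Nothing is required of the induced isomorphism $\Gal_k\to\Gal_{k'}$. Functoriality gives a map
\begin{equation}\label{eq:isom}
\Isom(X,Y) \longrightarrow \Isom\big(\pi_1(X/k),\pi_1(Y/k')\big)/\Inn \pi_1(Y)
\end{equation}
on the set of isomorphisms of schemes. The boldest version of Grothendieck's anabelian conjecture \cite{Gr} for these fields is the following.

\begin{ques}\label{ques}
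Is the map (\ref{eq:isom}) bijective whenever $\Gal_k$ is infinite?
\end{ques}

For number fields the answer is yes. The Neukirch--Uchida theorem identifies the two base fields, and then the theorems of Nakamura \cite{Na}, Tamagawa \cite{Ta1} and Mochizuki \cite{Mo1} apply. Neither step is available for $\bQ^\ab$. This field is not sub-$p$-adic, and its absolute Galois group is free according to a conjecture of Shafarevich.

Stix \cite[\S9]{St} proved a weak theorem for a class of fields which includes all $k$ with $k\bQ^\ab/\bQ^\ab$ finite, his condition (C): two hyperbolic curves of genus $0$ over such a field are isomorphic if their fundamental groups are isomorphic over $\Gal_k$. Hoshi, Mochizuki and Tsujimura \cite{HMT} treat isomorphisms of extensions over finite extensions of $\bQ^\ab$, but for configuration spaces of dimension at least $2$ of genus $0$ curves. The pro-$p$ theorem in genus $0$ of Tsujimura \cite{Ts} and the extension of the Neukirch--Uchida theorem by Minamide, Sawada and Tsujimura \cite{MST} reach other infinite extensions of $\bQ$, but not $\bQ^\ab$.

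\subsection{Results}
We say that $k\subset\Qb$ has \textbf{enough tame inertia} if for infinitely many primes $p$ it has a $p$-adic valuation whose value group is not $\ell$-divisible for some prime $\ell\ne p$. Our main result, Theorem \ref{thm:main}, states that \emph{the map (\ref{eq:isom}) is bijective if $k$ has enough tame inertia}. There is no condition on the subfield $k'\subset \Qb$, on the genus or on the cusps.

If moreover $k$ is Hilbertian, or Galois over a number field, then the geometric subgroups need not be given either (Corollary \ref{cor:abs}). Over the fields of condition (C) the theorem of Stix thus holds in every genus, for each individual isomorphism, and for abstract profinite groups. For example,
\[ \Out\big(\pi_1(\bP^1_{\bQ^\ab}-\{0,1,\infty\})\big) = \hat{\bZ}^\ast\times S_3 .\]

\subsection{A guide through the paper}
Section \ref{sec:fields} discusses the base fields. Sections \ref{sec:monodromy}--\ref{sec:char} provide a substitute for Neukirch's local correspondence. On the cohomology of an irreducible local system, all eigenvalues of a tame inertia element agree up to roots of unity. This property is group theoretic, and Theorem \ref{thm:char} shows that it characterizes tame inertia among the pro-$\ell$ elements that fix $\mu_{\ell^\infty}$. In contrast with the description of decomposition groups by tempered fundamental groups in \cite{HM3}, no place is given in advance.

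For the converse implication we need hypergeometric Galois representations inside the cohomology of geometrically irreducible local systems on an arbitrary curve. They are provided by Theorem \ref{thm:belyi}. Its closest relative is Petrov's universality theorem \cite{Pe} for $\bP^1-\{0,1,\infty\}$. The idea of finding this curve inside a configuration space comes from Matsumoto \cite{Ma} and Hoshi--Mochizuki \cite{HM}. Our transform of local systems is modelled on Katz's middle convolution \cite{Ka}, and twists by general characters are used to produce large monodromy by Lawrence and Sawin \cite{LS}.

Section \ref{sec:special} recovers the special fibre at a place of good reduction from the action of tame inertia. The use of resolution of nonsingularities and of $\mu_p$-torsors for anabelian purposes follows Tamagawa \cite{Ta2}, Lepage \cite{Le} and Mochizuki--Tsujimura \cite{MTs}. Section \ref{sec:main} returns to characteristic $0$ by letting the prime vary.

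We do not settle Question \ref{ques} in general. The method says nothing about fields without tame inertia, such as the maximal solvable extension of $\bQ$. Nor do we treat transcendental base fields, which occur in the other cases of the theorem of Stix. For them the statement would have to change: base change from $k$ to the field of Puiseux series over $k$ does not alter $\pi_1(X/k)$.

\subsection{Terminology}
A \textbf{number field} is a finite extension of $\bQ$, and a \textbf{place} is a nonarchimedean place of $\Qb$. We put $\overline X=X\otimes_k\Qb$. A \textbf{cover} of a curve over $\Qb$ is a connected finite \'etale cover. A \textbf{local system} is a lisse $\Qb_\ell$-sheaf, and $j$ always denotes the evident open immersion.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Fields with enough tame inertia}\label{sec:fields}

\subsection{Definition}
Let $v$ be a place not dividing the prime $\ell$. An \textbf{$\ell$-inertia group} at $v$ is a closed subgroup $\Sigma\cong\bZ_\ell$ of the inertia group of $v$ in $\Gal_\bQ$. The group $\Gal_k$ contains one if and only if $v(k^\ast)$ is not $\ell$-divisible. So the property of having enough tame inertia passes to subfields and to finite extensions.

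\begin{lem}\label{lem:examples}
The maximal nilpotent extension of a number field $F$ has enough tame inertia. So does every algebraic extension of $F$ that is unramified at infinitely many primes of $F$.
\end{lem}
\begin{pro}
Let $v$ have residue field $\bF_q$ on $F$, and let $\ell\nmid q(q-1)$. Every Galois $\ell$-extension of $F$ is unramified at $v$. Hence an $\ell$-inertia group at $v$ in $\Gal_F$ dies in all nilpotent quotients. The second claim is clear.
\end{pro}

\subsection{The geometric subgroup}

\begin{lem}\label{lem:geom}
Let $X/k$ and $Y/k'$ be hyperbolic curves over subfields of $\Qb$, and let some finite extension of $k$ be Hilbertian. Then every isomorphism of profinite groups $\pi_1(X)\to\pi_1(Y)$ is an isomorphism of extensions.
\end{lem}
\begin{pro}
By Artin--Schreier theory an infinite closed subgroup of $\Gal_\bQ$ has no nontrivial finite normal subgroup. The absolute Galois group of a Hilbertian field has no nontrivial finitely generated closed normal subgroup \cite[Proposition 16.11.6]{FJ}. So the same holds for $\Gal_k$, and the preimage $A$ of $\pig_1(Y)$ lies in $\pig_1(X)$. A nontrivial finitely generated closed normal subgroup of $\pig_1(X)$ is open \cite[Theorem 1.5]{MTa}. Thus $\pig_1(X)/A$ is a finite normal subgroup of $\Gal_{k'}$ with infinite quotient $\Gal_k$, and so it is trivial.
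\end{pro}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The monodromy of tame inertia}\label{sec:monodromy}

In this section $\Sigma$ is an $\ell$-inertia group at $v$ with fixed field $K$.

\subsection{Stable reduction}\label{subsec:stable}
For a hyperbolic curve $Z/\Qb$ let $Z_s$ be its stable reduction at $v$, with the cusps as marked points. Let $\Gamma_Z$ be the dual graph, in which the length of an edge is the thickness of the node. For a vertex $z$ we write $C_z$ for the normalized component and $g(z)$ for its genus. The points of $C_z$ above nodes of $Z_s$ are called the \textbf{nodes} of $C_z$. They correspond to the oriented edges that start at $z$.

The maximal pro-$\ell$ quotient $\pi_1^\ell(Z)$ is the fundamental group of a graph of pro-$\ell$ groups over $\Gamma_Z$. The conjugates of the vertex groups are the \textbf{verticial} subgroups. They are their own commensurators and have trivial centralizer, and those of different vertices are not commensurable, see \cite[\S1]{Mo2}.

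We call $Z$ \textbf{sturdy} if all components of $Z_s$ are smooth of genus at least $2$. Then $Z_s$ is also the stable reduction of the smooth compactification $Z^c$. Every sufficiently small open normal subgroup of $\pi_1^\ell(Z)$ defines a sturdy cover, so sturdy Galois covers are cofinal among all covers. Finite maps of proper hyperbolic curves extend to their stable models \cite[Proposition 4.4]{LL}.

\begin{thm}[Tamagawa {\cite[Theorem 0.2(v)]{Ta2}}]\label{thm:rns}
Let $Z$ be proper and let $x$ be a closed point of $Z_s$. There is a cover $Z_1\to Z$ such that $Z_{1,s}\to Z_s$ contracts a component to $x$.
\end{thm}

The property persists in larger covers. If $Z_1\to Z$ is Galois, then the connected components of the fibre above $x$ are permuted transitively. In this case \emph{every} point above $x$ lies on a component that is contracted to $x$.

\subsection{Dehn twists}\label{subsec:dehn}
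After shrinking $\Sigma$, the curve $Z$ descends to a number field in $K$ over which its cusps are rational and it has stable reduction at $v$. The action of $\Sigma$ then has the following description \cite{AMO}. The group $\pi_1^\ell(Z)$ is the pro-$\ell$ completion of $\pi_1(S)$ for an oriented surface $S$. Disjoint simple loops indexed by the edges $e$ cut $S$ into pieces $S_z$ indexed by the vertices. A suitable generator $\sigma$ of $\Sigma$ acts as the product of the $n_e$-th powers of the Dehn twists in these loops, where the $n_e$ are positive integers proportional to the lengths of the edges.

We use two consequences. First, by the Picard--Lefschetz formula and the positivity of the $n_e$, the element $\sigma$ is unipotent on $\rH_1(Z,\bQ_\ell)$, and its invariants are the kernel of the map to $\rH_1(\Gamma_Z,\bQ_\ell)$.

Secondly, the geometrically pro-$\ell$ fundamental group of $Z/K$ contains the fundamental group $\Pi$ of the mapping torus as a dense subgroup. For each vertex $z$ of the Bass--Serre tree of $S$ there is a unique lift $\sigma_z$ of $\sigma$ that centralizes the vertex group $\pi_z\subset\pi_1(S)$, and it lies in $\Pi$. For an edge $e$ from $z$ to $y$ we have
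\begin{equation}\label{eq:twist}
\sigma_{y}=\sigma_z\, c_e^{n_e},
\end{equation}
where $c_e\in\pi_z\cap\pi_y$ is the loop of $e$, oriented as a boundary component of the piece at $z$. Reversing $e$ inverts $c_e$.

\subsection{Homogeneity}
A continuous $\Qb_\ell$-representation of a group isomorphic to $\bZ_\ell$ is \textbf{homogeneous} if all eigenvalues of a generator agree up to roots of unity. The condition may be checked on an open subgroup. It passes to subquotients and to twists by characters.

\begin{prop}\label{prop:homog}
Let $X/K$ be a proper hyperbolic curve and let $V$ be an irreducible local system on $X$. Then $\rH^1(\overline X,V)$ is homogeneous.
\end{prop}
\begin{pro}
Choose an open normal subgroup of $\pi_1(X)$ that acts on $V$ through a pro-$\ell$ group, and such that Section \ref{subsec:dehn} applies to the corresponding curve $Z$. The restriction of $V$ is a sum of conjugate irreducible local systems $V_i$, and $\rH^1(\overline X,V)$ injects into $\bigoplus_i\rH^1(\overline Z,V_i)$. As $\Sigma$ is abelian, the summands are isomorphic representations of an open subgroup of $\Sigma$. So we may assume that $X=Z$ and that $V$ is an irreducible representation of $\Pi$.

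Let $w:\Qb_\ell^\ast\to\bQ$ be a homomorphism. Let $\mu$ be its largest value on an eigenvalue of any $\sigma_z$; it exists because the $\sigma_z$ fall into finitely many conjugacy classes. Let $V_z\subset V$ be the sum of the generalized eigenspaces of $\sigma_z$ for the eigenvalues of value $\mu$. It is stable under $\pi_z$.

Let $e$ be an edge from $z$ to $y$. As $c_e$ commutes with $\sigma_z$, equation (\ref{eq:twist}) and the maximality of $\mu$ give $w(\beta)\le 0$ for all eigenvalues $\beta$ of $c_e$ on $V_z$. On the other hand, the product of the boundary loops of $S_z$ is a product of commutators in $\pi_z$, and so has determinant $1$ on $V_z$. Therefore all $w(\beta)$ vanish, and $V_z\subset V_y$. It follows that $V_z$ is independent of $z$. It is then nonzero and stable under $\Pi$, hence equal to $V$.

Since $w$ was arbitrary, the eigenvalues of all $\sigma_z$ on $V$ agree up to roots of unity. The space $\rH^1(\overline X,V)$ injects into the middle term of the Mayer--Vietoris sequence
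\[ \bigoplus_e V^{c_e}\to \rH^1(\pi_1(S),V)\to\bigoplus_z\rH^1(\pi_z,V), \]
where the sums run over $\Gamma_X$. On the outer terms $\sigma$ acts through the action of the $\sigma_z$ on the coefficients.
\end{pro}

\subsection{Cusps}
Nakamura's description of the cuspidal inertia groups, see \cite[\S5]{St}, needs a base field that distinguishes tori from abelian varieties. We replace it by the following.

\begin{prop}\label{prop:cusps}
Let $X/K$ and $Y/K'$ be hyperbolic curves, with $K'\subset\Qb$ arbitrary. An isomorphism of extensions $\pi_1(X/K)\to\pi_1(Y/K')$ induces a bijection between the cuspidal inertia groups of $X$ and those of $Y$.
\end{prop}
\begin{pro}
We identify the two extensions. A hyperbolic curve is affine if and only if its geometric fundamental group is free, so we may assume that both curves are affine. Covers and graphs will refer to $\overline X$. For a cuspidal inertia group $B$ of $Y$ and a Galois cover $Z$, let $B_Z\cong\bZ_\ell$ be the image of $B\cap\pi_1(Z)$ in $\pi_1^\ell(Z)$.

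(1) \emph{The group $B_Z$ lies in a verticial subgroup.} Let $Z_H$ be the cover given by an open subgroup $H\supset B_Z$ of $\pi_1^\ell(Z)$. The decomposition group of the cusp normalizes $B$. So an open subgroup of $\Sigma$ preserves the span of $B_Z$ in $\rH_1(Z_H,\bQ_\ell)$, and by unipotence acts trivially on it. Hence $B_Z$ dies in $\rH_1(\Gamma_{Z_H},\bZ_\ell)$. The limit of the graphs $\Gamma_{Z_H}$ is the quotient of the pro-$\ell$ Bass--Serre tree by $B_Z$. Its first homology is $B_Z$ modulo the subgroup generated by the vertex stabilizers, see \cite[\S3.9]{Ri}. So these stabilizers generate $B_Z\cong\bZ_\ell$, and one of them equals $B_Z$.

(2) \emph{If $Z$ is sturdy and the vertex $z$ carries a cusp, then some $B$ fixes $z$.} Cut $S$ along a nonseparating arc in $S_z$ from the cusp to itself. This writes $\pi_1^\ell(Z)$ as a free pro-$\ell$ product $\bZ_\ell\ast A$, and the verticial subgroups of all other vertices are conjugate into $A$. The quotient of $\pi_1^\ell(Z)$ by all $B_Z$ is the pro-$\ell$ fundamental group of a proper curve. Its cup product is nondegenerate, so it has no free factor $\bZ_\ell$. Therefore some $B_Z$ is not conjugate into $A$. By (1), the vertex $z$ is then the only vertex with a verticial subgroup containing $B_Z$. As $B$ centralizes $B_Z$, it fixes $z$.

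(3) Let $I$ be the inertia group of a compatible system of cusps $x_Z$ above a cusp of $X$. Let $Z$ be a sturdy Galois cover. By Theorem \ref{thm:rns} for $Z^c$, there is a larger sturdy Galois cover $Z_1$ in which the component carrying $x_{Z_1}$ is contracted to the reduction of $x_Z$. By (2) some $B$ fixes this component, and hence fixes $x_Z$. The cusps of the universal cover of $Y$ form a compact set, so a single $B$ fixes all $x_Z$. Then $B\subset I$, and $B=I$ because cuspidal inertia groups are maximal abelian subgroups \cite[\S3]{St}.

Thus every cuspidal inertia group of $X$ is one of $Y$. If $Y$ had others, then for sturdy $Z$ the group $\pi_1(Z^c)$ would also be the fundamental group of an affine curve. But it is not free.
\end{pro}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Belyi theorem for local systems}\label{sec:belyi}

In this section $Y/\Qb$ is a proper curve of genus at least $2$ with Jacobian $J$, and $Y_n$ is the space of $n$ distinct ordered points on $Y$.

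A local system over $\Qb$ is \textbf{pure} if it extends to a pointwise pure lisse sheaf on a model over a ring of $S$-integers. Local systems with finite monodromy are pure. By Deligne \cite[3.4.12, 3.2.3]{De}, pure local systems are semisimple, and the functor $\rH^1(Y,j_\ast(-))$ preserves purity.

\subsection{General twists}
Let $L$ be a rank one local system of finite order on $J$. We write $L(x-y)$ for its pullback along $(x,y)\mapsto [x-y]$. A statement holds for \textbf{general} $L$ if it holds for all such $L$ in a dense Zariski open subset of the character torus. Such $L$ exist, because torsion points are dense.

\begin{lem}\label{lem:gv}
Let $\cG$ be a constructible sheaf on $Y_2$. Then $\rH^i_c\big(Y_2,\cG\otimes L(y_2-y_1)\big)=0$ for $i>2$ and general $L$.
\end{lem}
\begin{pro}
The difference map $d:Y_2\to J$ has at most two points in each fibre, as $Y$ has at most one pencil of degree $2$. So $\rR d_!\cG$ is a sheaf with support of dimension at most $2$, and lies in perverse degrees $\le 2$. The generic vanishing theorem \cite[Theorem 1.1]{KW} says that a general twist of a perverse sheaf on $J$ has cohomology only in degree $0$.
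\end{pro}

\subsection{A transform that preserves irreducibility}
Write points of $Y_{n+1}$ as $(y_1,\dots,y_n,z)$. Let $\pi:Y_{n+1}\to Y_n$ and $\bar\pi:Y_n\times Y\to Y_n$ be the maps that forget $z$. For a local system $\cF$ on $Y_{n+1}$ we put
\[ \cF_L=\cF\otimes L(z-y_1),\qquad \Phi_L(\cF)=\rR^1\bar\pi_\ast\, j_\ast\cF_L .\]
The boundary consists of $n$ disjoint sections, so $\Phi_L(\cF)$ is a local system on $Y_n$ whose formation commutes with base change. It is pure if $\cF$ is.

\begin{prop}\label{prop:irr}
Let $n\ge1$, and let $\cF$ be pure, irreducible and ramified along $z=y_n$. Then $\rR^i\bar\pi_\ast j_\ast\cF_L=0$ for $i\ne1$. For general $L$ the local system $\Phi_L(\cF)$ is irreducible or zero.
\end{prop}
\begin{pro}
The fundamental group of a fibre of $\pi$ is a normal subgroup that acts nontrivially on the irreducible representation $\cF_L$. So it has neither invariants nor coinvariants. This proves the first claim, and shows that $\rR\pi_!\cF_L$ and $\rR\pi_!\cF_L^\vee$ are concentrated in degree $1$. These two local systems surject onto $W=\Phi_L(\cF)$ and onto $W^\vee$. By Poincar\'e duality and the K\"unneth formula,
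\[ \dim\End(W)=\dim\rH^{2n}_c(Y_n,W\otimes W^\vee)\le\dim\rH^{2n+2}_c\big(Y_{n+1}\times_{Y_n}Y_{n+1},(\cF\boxtimes\cF^\vee)\otimes L(z_1-z_2)\big). \]
The closed subset $z_1=z_2$ contributes $\rH_c^{2n+2}(Y_{n+1},\cF\otimes\cF^\vee)$, which has dimension $1$. As $W$ is semisimple, it remains to show that the open complement $Y_{n+2}$ contributes nothing.

Let $q:Y_{n+2}\to Y_2$ be the map $(z_1,z_2)$. We claim that $\rR^{2n}q_!(\cF\boxtimes\cF^\vee)=0$. Its stalk is dual to $\Hom\big(\cF(-,z_1),\cF(-,z_2)\big)$, taken on the fibre of $q$. The image of such a homomorphism is unramified along $y_n=z_2$, because $\cF(-,z_1)$ is. So it is fixed by the normal subgroup $N$ of $\pi_1(\{z=z_2\})$ generated by a meridian of that divisor. The monodromy of the fibration $z:Y_{n+1}\to Y$ preserves the conjugacy class of the meridian. Hence $N$ is normal in $\pi_1(Y_{n+1})$. It acts nontrivially on $\cF$, so $\cF^N=0$, and the claim follows.

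Thus $\rR^bq_!(\cF\boxtimes\cF^\vee)$ vanishes for $b>2n-1$. By Lemma \ref{lem:gv} and the Leray spectral sequence, the cohomology with compact support of $Y_{n+2}$ vanishes above degree $2n+1$ for general $L$.
\end{pro}

\subsection{The tripod inside a curve}
Let $T=\bP^1-\{0,1,\infty\}$. A local system with finite monodromy descends to one with finite monodromy over a number field, and we always use such models.

\begin{thm}\label{thm:belyi}
Let $\cE$ be an irreducible local system with finite monodromy on $T_{\Qb}$ such that $M=\rH^1(\bP^1_{\Qb},j_\ast\cE)$ has dimension at least $2$. Then there are a model of $Y$ over a number field $F$, a geometrically irreducible local system $V$ on this model, and a $\Gal_F$-equivariant surjection
\[ \rH^1(Y,V)\surj M(-1).\]
\end{thm}
\begin{pro}
We enlarge $F$ during the proof so that all sheaves and maps are defined over $F$.

(1) Let $P$ be the blow-up of $Y^3$ along the small diagonal. The complement of $Y_3$ in $P$ has normal crossings. The exceptional divisor is $E=Y\times\bP^1$ with coordinate $t=(z-y_1)/(y_2-y_1)$, and the other three boundary divisors meet it in $t=0,1,\infty$. Put $E^\circ=Y\times T$.

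Let $D$ be the profinite fundamental group of a punctured tubular neighbourhood of $E^\circ$. The map $D\to\pi_1(Y_3)$ is injective. Indeed, forgetting $z$ and then $y_2$ filters both groups, and the homotopy sequences of the $Y_n$ are exact on the left \cite[Proposition 2.2]{MTa}. The maps on the graded pieces are
\[ \pi_1(T)\to\pi_1(Y-\{y_1,y_2\}),\qquad \hat\bZ\to\pi_1(Y-\{y_1\}),\qquad \pi_1(Y)=\pi_1(Y).\]
The first two are completions of inclusions of finitely generated subgroups into free groups, and so are injective by M.~Hall's theorem.

Inflate $\cE$ along $D\to\pi_1(E^\circ)\to\pi_1(T)$. By Frobenius reciprocity it occurs in an irreducible local system $\cF$ with finite monodromy on $Y_3$. The sheaf $\cE$ is ramified at $t=1$, as otherwise $M=0$. So $\cF$ is ramified along $z=y_2$. By Proposition \ref{prop:irr} we can choose $L$ such that $W=\Phi_L(\cF)$ is irreducible or zero.

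(2) Let $i:Y\to Y^2$ be the diagonal. We construct a surjection of sheaves
\begin{equation}\label{eq:quot}
i^\ast j_\ast W\surj M
\end{equation}
onto the constant sheaf. Let $\overline\cF=j_\ast\cF_L$ on $P$, and let $\rho:P\to Y^2$ be the projection to $(y_1,y_2)$. We claim that the natural map $\rR^1\rho_\ast\overline\cF\to j_\ast W$ is an isomorphism. Let $B$ be a small ball around a point of the diagonal and put $B^\circ=B\cap Y_2$. As $\rho_\ast\overline\cF$ vanishes on $Y_2$, the map on stalks is the restriction
\[ \rH^1(\rho^{-1}B,\overline\cF)\to\rH^1(\rho^{-1}B^\circ,\overline\cF)=\rH^0(B^\circ,W). \]
It is injective because $\overline\cF$ is the direct image of its restriction to $\rho^{-1}Y_2$. Since the monodromy is finite and the boundary has normal crossings, $\overline\cF[3]$ is the intersection complex of $\cF_L$. So the map is surjective by the local invariant cycle theorem \cite[6.2.9]{BBD}.

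The fibre of $\rho$ above a point of the diagonal consists of $Y$ and $\bP^1$ meeting in one point. By Mayer--Vietoris its first cohomology surjects onto $\rH^1(\bP^1,\overline\cF)$, which in turn surjects onto $\rH^1(\bP^1,j_\ast(\overline\cF|_T))$. The twist $L(z-y_1)$ is trivial on $E$, so the pullback of $\cE$ is a direct summand of $\overline\cF|_{E^\circ}$. Projecting onto it gives (\ref{eq:quot}).

(3) In particular $W\neq0$. Moreover $W$ is ramified along the diagonal. Otherwise $j_\ast W=W_1\boxtimes W_2$ with irreducible factors, and a constant quotient of $W_1\otimes W_2$ has rank at most $1$.

So Proposition \ref{prop:irr} applies to $W$. Choose $L'$ such that $V=\Phi_{L'}(W)$ is irreducible or zero, and such that $\rH^3_c(Y_2,W_{L'})=0$ by Lemma \ref{lem:gv}. The twist $L'(y_2-y_1)$ is trivial on the diagonal. We obtain
\[ \rH^1(Y,V)=\rH^2(Y^2,j_\ast W_{L'})\surj\rH^2(Y,i^\ast j_\ast W)\surj\rH^2(Y,M)=M(-1), \]
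where the first arrow is onto by the vanishing of $\rH^3_c$, and the second by (\ref{eq:quot}).
\end{pro}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Anabelian characterization of tame inertia}\label{sec:char}

\subsection{Kummer characters}
Let $\Sigma\cong\bZ_\ell$ be a closed subgroup of $\Gal_\bQ$ whose fixed field $K$ contains $\mu_{\ell^\infty}$. We fix generators of $\Sigma$ and of $\bZ_\ell(1)$. Evaluating Kummer cocycles at the generator $\sigma\in\Sigma$ gives a homomorphism
\[ \kappa:K^\ast\to\bZ_\ell \]
that is surjective modulo $\ell$ and has $\kappa(-1)=0$.

\begin{prop}\label{prop:trop}
Assume that every representation $M$ as in Theorem \ref{thm:belyi} is homogeneous for an open subgroup of $\Sigma$. Then for $\lambda\in K-\{0,1\}$ the values $a=\kappa(\lambda)$ and $b=\kappa(1-\lambda)$ satisfy $ab(a-b)=0$.
\end{prop}
\begin{pro}
Put $(e_1,e_2,e_3)=(0,1,\lambda)$ and $U=\bP^1_K-\{e_1,e_2,e_3,\infty\}$, with coordinate $x$. The group $\pi_1^\ell(\overline U)$ is free on inertia generators $\gamma_i$ at the $e_i$. The Kummer classes of the functions $x-e_j$ are homomorphisms $k_j:\pi_1(U)\to\bZ_\ell$ with $k_j(\gamma_i)=\delta_{ij}$. They identify $H=\rH_1(\overline U,\bZ_\ell)$ with $\bZ_\ell^3$.

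(1) \emph{There is a finite set $R\subset H-\{0\}$ such that $\rH^1(\overline U,\psi)$ is homogeneous for every character $\psi$ of $H$ of finite order that is nontrivial on each element of $R$.}

By Belyi's theorem \cite{Be} there is a finite map $\beta:\bP^1\to\bP^1$ over $\Qb$, \'etale over $T$, with $U_0=\beta^{-1}(T)\subset\overline U$. Let $\cE=\beta_\ast(\psi|_{U_0})$. Then $\dim\End(\cE)$ is the number of components of $U_0\times_TU_0$ on which the two pullbacks of $\psi$ agree. On a component other than the diagonal, with coordinates $(x,x')$, the units $x/x'$ and $(x-1)/(x'-1)$ are not both constant. So the difference of the two maps from its fundamental group to $H$ has a nonzero element in its image. Let $R$ consist of one such element for each of these components, and of the classes of $\gamma_1,\gamma_2,\gamma_3$ and $\gamma_1\gamma_2\gamma_3$. For $\psi$ as in the claim, $\cE$ is irreducible and $\rH^1(\bP^1,j_\ast\cE)=\rH^1(\overline U,\psi)$ has dimension $2$. So the assumption applies.

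(2) We compute the action to first order. Lift $\sigma$ to $\tilde\sigma\in\pi_1(U)$ with $k_j(\tilde\sigma)=0$ for all $j$. Then $\tilde\sigma\gamma_i\tilde\sigma^{-1}=f_i\gamma_if_i^{-1}$, where $f_i$ is geometric and $f_i^{-1}\tilde\sigma$ lies in the decomposition group at $e_i$. Hence $k_j(f_i)=-\kappa(e_i-e_j)$ for $j\ne i$.

For $0\ne s\in\bZ_\ell^3$ let $\psi$ be the character $\gamma_i\mapsto t^{s_i}$ with values in the units of $\Lambda=\bZ_\ell[[t-1]]$. The $1$-cocycles $c$ for $\psi$ form a free $\Lambda$-module with coordinates $c(\gamma_i)$. Let $G(t)$ be the matrix of conjugation by $\tilde\sigma$ on this module. From $c(f\gamma f^{-1})=\psi(f)c(\gamma)+(1-\psi(\gamma))c(f)$ we get
\[ G(t)\equiv 1-(t-1)A \pmod{(t-1)^2},\qquad
A=\begin{pmatrix} as_3&0&-as_1\\ 0&bs_3&-bs_2\\ -as_3&-bs_3&as_1+bs_2\end{pmatrix}. \]
The matrix $G(t)$ fixes the coboundaries, and accordingly $A$ has the eigenvalue $0$. The squared difference of the other two eigenvalues of $A$ is
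\begin{align*}
Q(s)&=\big(a(s_1+s_3)+b(s_2+s_3)\big)^2-4ab\,s_3(s_1+s_2+s_3)\\
&=r_1^2+r_2^2+r_3^2-2r_1r_2-2r_1r_3-2r_2r_3,
\end{align*}
where $(r_1,r_2,r_3)=(as_1,-bs_2,(b-a)s_3)$. If $\xi$ is the ratio of the two remaining eigenvalues of $G(t)$, then
\[ f(t):=\xi+\xi^{-1}=\frac{(\tr G(t)-1)^2}{\det G(t)}-2\in\Lambda,\qquad f(t)\equiv 2+Q(s)(t-1)^2\pmod{(t-1)^3}. \]

(3) Suppose that $ab(a-b)\ne0$. For $r_3=r_1+r_2$ we have $Q=-4r_1r_2$. So the open set of $s\in\bZ_\ell^3$ for which $Q(s)$ is not a square in $\bQ_\ell$ is nonempty. We choose $s$ in it with $\langle s,h\rangle\ne0$ for all $h\in R$.

For almost all $\zeta\in\mu_{\ell^\infty}$, step (1) applies to the specialization $t=\zeta$. So $f(\zeta)=\xi+\xi^{-1}$ with a root of unity $\xi$. Its order is a power of $\ell$, because $G(\zeta)\equiv1$ modulo $\zeta-1$. Let $m=\ell+1$, and let $P_m$ be the polynomial with $P_m(u+u^{-1})=u^m+u^{-m}$. The automorphism of $\bQ_\ell(\mu_{\ell^\infty})$ that raises $\mu_{\ell^\infty}$ to the $m$-th power gives $f(\zeta^m)=P_m(f(\zeta))$. By Weierstra\ss{} preparation,
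\[ f(t^m)=P_m\big(f(t)\big). \]
Expand $f(e^y)=2+Q(s)y^2+\sum_{n\ge3}g_ny^n$. As $P_m'(2)=m^2$, the equation expresses $(m^n-m^2)g_n$ through the earlier coefficients. So it has only one solution of this shape, namely $2\cosh(\sqrt{Q(s)}\,y)$. Hence $(t\,\frac{d}{dt})^2f=Q(s)f$.

Finally write $f(t)=\int t^z\,d\nu(z)$ with a $\bZ_\ell$-valued measure $\nu$ on $\bZ_\ell$. The differential equation says that $(z^2-Q(s))\nu=0$. The continuous function $z^2-Q(s)$ has no zero on $\bZ_\ell$, so $\nu=0$. This contradicts $f(1)=2$.
\end{pro}

\subsection{Characterization}
We recall the theorem on rigid elements of Arason, Elman and Jacob \cite[Theorem 2.16]{AEJ}, see also \cite[Theorem 2.2.7]{EP}. Let $N\subset K^\ast$ be a subgroup containing $-1$ such that $1+x\in N\cup xN$ for all $x\in K^\ast-N$. Then $K$ has a valuation whose units lie in a subgroup $N_1\supset N$ with $(N_1:N)\le2$.

\begin{thm}\label{thm:char}
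Let $\Sigma\cong\bZ_\ell$ be a closed subgroup of $\Gal_\bQ$ with fixed field $K$, and let $Y/K$ be a proper hyperbolic curve. The following are equivalent.
\begin{enumerate}
\item[(a)] $\Sigma$ is an $\ell$-inertia group.
\item[(b)] $\Sigma$ acts trivially on $\rH^2(\overline Y,\bZ_\ell)$, and $\rH^1(\overline Y,V)$ is homogeneous for every geometrically irreducible local system $V$ on $Y$ over a finite extension of $K$.
\end{enumerate}
\end{thm}
\begin{pro}
Condition (a) implies (b) by Proposition \ref{prop:homog}, and because the $\ell$-adic cyclotomic character is unramified outside $\ell$.

Assume (b). Then $\mu_{\ell^\infty}\subset K$, and by Theorem \ref{thm:belyi} the assumption of Proposition \ref{prop:trop} holds. Taking $\lambda=-x$ we find that $\kappa(x)\ne0$ implies $\kappa(1+x)\in\{0,\kappa(x)\}$. So the theorem on rigid elements applies to $N=\ker(\kappa)$. As $K^\ast/N$ is torsion free we have $N_1=N$, and $\kappa$ factors through a valuation $v$ of $K$.

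Choose $x$ with $\kappa(x)\notin\ell\bZ_\ell$. Then $v(x)$ is not divisible by $\ell$ in $v(K^\ast)$. In particular $v$ is nontrivial and extends to a place. It does not divide $\ell$, since an $\ell$-adic valuation of $K\supset\bQ(\mu_{\ell^\infty})$ has an $\ell$-divisible value group. The unique extension $K(\sqrt[\ell]{x})$ of degree $\ell$ is totally ramified at $v$. So the inertia group of $v$ in $\Sigma$ is all of $\Sigma$.
\end{pro}

\begin{cor}\label{cor:local}
Let $X/k$ and $Y/k'$ be proper hyperbolic curves over subfields of $\Qb$. An isomorphism of extensions $\pi_1(X/k)\to\pi_1(Y/k')$ maps the $\ell$-inertia groups in $\Gal_k$ to $\ell$-inertia groups in $\Gal_{k'}$.
\end{cor}
\begin{pro}
The cohomology groups in (b) are those of the geometric fundamental group, so condition (b) only depends on the extension.
\end{pro}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Anabelian geometry of the special fibre}\label{sec:special}

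In this section $X$ and $Y$ are proper hyperbolic curves over $\Qb$, and $\alpha:\pi_1(X)\to\pi_1(Y)$ is an isomorphism. We assume that $\alpha$ extends to an isomorphism of extensions for models of the curves over the fixed fields of two $\ell$-inertia groups, at places $v\mid p$ and $v'\mid p'$ respectively. A cover $Z$ of $X$ corresponds under $\alpha$ to a cover $Z'$ of $Y$, and a map $f$ of covers to a map $f'$. We reduce $Z$ at $v$ and $Z'$ at $v'$.

\subsection{Graphs}
We say that a map of covers sends the vertex $z_1$ to the vertex $z_2$ if it maps the first component onto the second. Then every point of $C_{z_1}$ above a node of $C_{z_2}$ is a node. Indeed, a coordinate on the annulus of the node pulls back to a unit of nonconstant absolute value, and an open disc has no such unit.

\begin{lem}\label{lem:graphs}
For each cover $Z$ the map $\alpha$ induces an isomorphism $\Gamma_Z\to\Gamma_{Z'}$, written $z\mapsto z'$, that preserves genera and multiplies all lengths by the same constant.

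A map of covers $f$ sends $z_1$ to $z_2$ if and only if $f'$ sends $z_1'$ to $z_2'$. In that case $f$ sends a node of $C_{z_1}$ to a given node of $C_{z_2}$ if and only if $f'$ does so for the corresponding nodes.
\end{lem}
\begin{pro}
The combinatorial Grothendieck conjecture, proved in \cite[Corollary 2.7(iii)]{Mo2}, says the following for proper curves: an isomorphism $\pi_1^\ell(Z)\to\pi_1^\ell(Z')$ that is compatible with the outer actions of open subgroups of the pro-$\ell$ tame inertia groups comes from an isomorphism of graphs of groups. This gives $\Gamma_Z\to\Gamma_{Z'}$. The genus $g(z)$ is read off from the vertex group modulo its edge groups.

Let $\sigma,\sigma'$ be generators as in Section \ref{subsec:dehn}, with $\sigma$ mapping to $\sigma'^u$. Up to conjugation $\alpha$ maps $c_e$ to $c_{e'}^{\ep_e}$ with $\ep_e\in\bZ_\ell^\ast$, and $\ep_e$ does not depend on the orientation of $e$. In an abelianized vertex group the relation $\sum c_e=0$ generates all relations among the boundary loops. As $\Gamma_Z$ is connected, $\ep=\ep_e$ is independent of $e$. By its uniqueness $\sigma_z$ maps to $(\sigma'_{z'})^u$. So (\ref{eq:twist}) gives $\ep n_e=un_{e'}$, which is the claim on lengths.

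If $f$ sends $z_1$ to $z_2$, then it maps a verticial subgroup of $z_1$ onto an open subgroup of a verticial subgroup of $z_2$. If $f$ contracts the component, the image is procyclic. In the first case the inertia group of a node $x$ of $C_{z_1}$ maps onto an open subgroup of the inertia group of $f(x)$ if $f(x)$ is a node, and to $1$ otherwise. These criteria are preserved by $\alpha$.
\end{pro}

\subsection{Points}

\begin{lem}\label{lem:points}
There are unique bijections $x\mapsto x'$ between the closed points of $C_z$ and of $C_{z'}$, for all vertices $z$ of all covers, that extend the bijections on nodes and commute with maps of covers.
\end{lem}
\begin{pro}
Let $x\in C_z$. By Theorem \ref{thm:rns} there is a Galois cover $Z_1\to Z$ in which all points $x_1\in C_{z_1}$ above $x$, for all $z_1$ above $z$, are nodes. We must define $x'$ as the image of $x_1'$. The pairs $(z_1,x_1)$ are permuted transitively by the Galois group, and any two such covers are dominated by a third. So $x'$ is well defined by Lemma \ref{lem:graphs}, and it is compatible with maps of covers. The same construction for $\alpha^{-1}$ gives the inverse.
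\end{pro}

We extend $x\mapsto x'$ linearly to divisors. From now on we assume that \textbf{$p$ is odd and $X$ has good reduction at $v$}.

\begin{lem}\label{lem:samep}
The curve $Y$ has good reduction at $v'$, and $p'=p$.
\end{lem}
\begin{pro}
Good reduction means that the graph is a point, so $Z$ has good reduction if and only if $Z'$ has. If a cyclic cover of degree $p$ of $X$ has good reduction, then by Riemann--Hurwitz it reduces to an \'etale cover of $X_s$. The $p$-rank of $X_s$ is smaller than twice its genus, so some cyclic cover of degree $p$ has bad reduction. For $p'\ne p$ this cannot happen for $Y$.
\end{pro}

\subsection{The different of a $\mu_p$-torsor}
We regard $\Gamma_Z$ as the skeleton of the Berkovich curve of $Z$ over the completion $C$ of $\Qb$ at $v$. The branches at a vertex $z$ are the closed points of $C_z$. Choosing a primitive $p$-th root of unity on either side, we obtain from $\alpha$ an isomorphism $c\mapsto c'$ from $\rH^1(Z,\mu_p)$ to $\rH^1(Z',\mu_p)$.

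Let $f:Z_1\to Z$ be the torsor of a class $c\ne0$, and let $\delta(y)\geq 0$ be the valuation of the different of the extension of completed residue fields $\cH(y)/\cH(f(y))$. We write $\partial_b\delta$ for its outgoing slope along a branch $b$, and $n_y$, $n_b$ for the orders of the stabilizers in $\mu_p$. We use two results of Cohen, Temkin and Trushin \cite[\S2.4, Theorem 4.5.4]{CTT}. If $t_1$ and $t$ are tame monomial parameters at $y$ and $f(y)$, then $\delta(y)=v\big((dt/t)/(dt_1/t_1)\big)$. At a point $y$ of type $2$,
\begin{equation}\label{eq:RH}
2g(y)-2-n_y\big(2g(f(y))-2\big)=\sum_b\big(\partial_b\delta+n_b-1\big).
\end{equation}

\begin{lem}\label{lem:slopes}
The different functions of $c$ and $c'$ have the same slopes along corresponding branches at the vertices of $\Gamma_{Z_1}$ and $\Gamma_{Z_1'}$.
\end{lem}
\begin{pro}
The complement of the vertices of $\Gamma_{Z_1}$ consists of open annuli, one for each edge, and open discs. As $p$ is odd, no edge is inverted by $\mu_p$. So $f$ maps each annulus onto an annulus and each disc onto a disc, and the derivative is a unit because $f$ is \'etale. Hence $\delta$ is affine on the edges, and $\partial_b\delta=1-n_b$ for all branches that are not edges.

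Equation (\ref{eq:RH}) now prescribes, at each vertex, the sum of the outgoing slopes of $\delta$ along the edges. By Lemma \ref{lem:graphs} these sums are the same for $c$ and $c'$; note that $g(f(y))=0$ if $f(y)$ is not a vertex of $\Gamma_Z$. A function on a connected metric graph that is affine on the edges is determined by these sums up to a constant. Its slopes do not change when all lengths are multiplied by the same factor.
\end{pro}

We call $c$ \textbf{inseparable} at a vertex $z$ of $\Gamma_Z$ if $z$ has a single preimage $z_1$ and $C_{z_1}\to C_z$ is inseparable. For $g(z)\ge2$ this says that the preimage is a single vertex of the same genus, so that $c'$ is then inseparable at $z'$. By the usual classification of $\mu_p$-torsors, see \cite{Sa}, an inseparable class is represented at $z$ by a function $u$ of one of two types, and gives a differential form $\omega_c\ne0$ on $C_z$:
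\begin{enumerate}
\item[(i)] $v(u)=0$ and the reduction $\bar u$ is not a $p$-th power. Then $\omega_c=d\bar u/\bar u$.
\item[(ii)] $u=1+aw$ with $a\in C$, $0<v(a)<\frac{p}{p-1}v(p)$ and $v(w)=0$, and $\bar w$ is not a $p$-th power. Then $\omega_c=d\bar w$.
\end{enumerate}
For the branch $b$ at $z_1$ above $x\in C_z$ we have
\begin{equation}\label{eq:slope}
\partial_b\delta=-(p-1)(\ord_x\omega_c+1).
\end{equation}
Indeed, if $\omega_c$ has a simple pole at $x$, then $u^{1/p}$ and $u$ are tame monomial parameters along the branch, and $\delta=v(p)$ there. Otherwise we can modify $u$ by a $p$-th power so that $v(u-1)$ has slope $\ord_x\omega_c+1$, prime to $p$, along $x$. The parameters $u^{1/p}-1$ and $u-1$ give $\delta=v(p)-(1-\frac1p)v(u-1)$, and $f$ multiplies lengths along $b$ by $p$.

By Lemma \ref{lem:slopes} and (\ref{eq:slope}), if $g(z)\ge2$ and $c$ is inseparable at $z$, then
\begin{equation}\label{eq:div}
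\divisor(\omega_{c'})=\divisor(\omega_c)'.
\end{equation}

\subsection{Logarithmic forms}
Every class $c$ is represented by a function $u$ with $v(u)=0$ at $z$. The rule $\dlog_z(c)=d\bar u/\bar u$ defines a homomorphism from $\rH^1(Z,\mu_p)$ to the logarithmic forms on $C_z$. It is nonzero precisely on the classes of type (i).

\begin{lem}\label{lem:log}
Let $z$ be a vertex of genus at least $2$ with at least two nodes, such that $\Gamma_Z-\{z\}$ is connected.
\begin{enumerate}
\item Every form $dh/h$ on $C_z$ whose poles are nodes lies in the image of $\dlog_z$.
\item If $\dlog_z(c)\ne0$, then $\dlog_{z'}(c')\ne0$, and the divisors of the two forms correspond.
\end{enumerate}
\end{lem}
\begin{pro}
(1) Let $J$ be the group of $C$-points of the Jacobian of $Z$, so that $\rH^1(Z,\mu_p)=J[p]$. Let $J^0\subset J$ be the divisible group of integral points of $\Pic^0$ of the stable model. Then $J/J^0$ is the group of rational points of the Jacobian of the metric graph $\Gamma_Z$, see \cite{BR}. Hence $J[p]$ surjects onto $(J/J^0)[p]=\rH_1(\Gamma_Z,\bF_p)$. This map sends the class of a function $u$ to the slopes of $v(u)$ modulo $p$, and the slopes at $z$ are the residues of $d\bar u/\bar u$.

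The residues of $dh/h$ lie in $\bF_p$ and add up to zero. They extend to a cycle because $\Gamma_Z-\{z\}$ is connected. So we may assume that $dh/h$ has no poles, and then it corresponds to a $p$-torsion point of $\Pic^0(C_z)$. The reduction $J^0\to\Pic^0(C_z)$ is surjective with $p$-divisible kernel, so this point lifts to $J^0[p]$.

(2) By (\ref{eq:div}) we only have to show that $c'$ is of type (i). This is clear if $\dlog_z(c)$ has a pole, because an exact form has no simple pole. Otherwise choose by (1) a class $c_0$ for which $\dlog_z(c_0)$ has a pole; a cycle through $z$ provides such a form. If $\dlog_{z'}(c')=0$, the first case shows that $\dlog_z(c_0+c)$ and $\dlog_z(c_0)$ have the same divisor. Then $\dlog_z(c)$ is a nonzero constant multiple of $\dlog_z(c_0)$ and has a pole after all.
\end{pro}

\subsection{Functions}
A nonconstant function $h$ on a proper curve is determined by the divisors of $h$ and $1-h$.

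\begin{lem}\label{lem:functions}
For every nonconstant function $h$ on $X_s$ there is a unique function $h^\sharp$ on $Y_s$ with $\divisor(h^\sharp)=\divisor(h)'$ and $\divisor(1-h^\sharp)=\divisor(1-h)'$.
\end{lem}
\begin{pro}
Extracting $p$-th roots we may assume that $dh\ne0$. Choose a sturdy Galois cover $Z\to X$ and a vertex $z$ above $X_s$ such that all points of $C_z$ above $h^{-1}\{0,1,\infty\}$ are nodes. Let $D$ be the stabilizer of $z$. The map $C_z/D\to X_s$ is purely inseparable, so a power of Frobenius identifies the two curves as schemes, compatibly with their points. The same holds for $C_{z'}/D$ and $Y_s$. In this way we regard $h$ as a $D$-invariant function on $C_z$ with $dh\ne0$.

There is a cyclic \'etale cover of $Z_s$ of degree $\ell$ that splits over $C_z$ and is connected over every other component. It lifts to a cover $Z^+\to Z$. A vertex $z^+$ above $z$ has $C_{z^+}=C_z$, and likewise on the side of $Y$. It satisfies the assumptions of Lemma \ref{lem:log}, because the other lifts of $z$ keep the graph connected.

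So there are classes $c_0,c_1\in\rH^1(Z^+,\mu_p)$ with the forms $\omega_0=dh/h$ and $\omega_1=dh/(h-1)$. We have
\[ h=\frac{\omega_1}{\omega_1-\omega_0},\qquad 1-h=\frac{-\omega_0}{\omega_1-\omega_0}. \]
Let $\eta_0,\eta_1$ be the logarithmic forms of $c_0',c_1'$, and put $h^\sharp=\eta_1/(\eta_1-\eta_0)$. By Lemma \ref{lem:log}(2) for $c_0$, $c_1$ and $c_1-c_0$, the two required equations hold on $C_{z'}$. By uniqueness $h^\sharp$ is $D$-invariant. The ramification indices of $C_z\to C_z/D$ are determined by the action of $D$ on points, so they agree with those of $C_{z'}\to C_{z'}/D$. Hence the equations also hold on $Y_s$.
\end{pro}

The last step is a variant of Uchida's recovery of addition from values of functions \cite{Uc}.

\begin{thm}\label{thm:special}
The bijection $x\mapsto x'$ is induced by a unique isomorphism of schemes $\ph:X_s\to Y_s$. If $\Qb$-linear automorphisms $\gamma$ of $X$ and $\gamma'$ of $Y$ correspond under $\alpha$ as outer automorphisms, then $\ph\circ\gamma=\gamma'\circ\ph$.
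\end{thm}
\begin{pro}
Modulo constants the map $h\mapsto h^\sharp$ is multiplicative. Let $x_1\ne x_2$, and let $h$ be a unit at both points. If $h(x_1)=h(x_2)$, then Lemma \ref{lem:functions} for $h/h(x_1)$ gives $h^\sharp(x_1')=h^\sharp(x_2')$. So there is a homomorphism $\tau_{x_1,x_2}$ between the multiplicative groups of the constant fields with
\[ h^\sharp(x_1')/h^\sharp(x_2')=\tau_{x_1,x_2}\big(h(x_1)/h(x_2)\big). \]
It is symmetric in $x_1,x_2$. Functions with $h(x_2)=h(x_3)$ show that $\tau_{x_1,x_2}=\tau_{x_1,x_3}$. Hence $\tau=\tau_{x_1,x_2}$ is independent of the points. Taking for $x_2$ a point with $h(x_2)=1$, we get
\[ h^\sharp(x')=\tau(h(x)) \]
wherever $h$ is a unit. As $(1-h)^\sharp=1-h^\sharp$, we have $\tau(1-t)=1-\tau(t)$ for $t\neq0,1$, so $\tau$ is a homomorphism of fields. By the displayed formula, $h\mapsto h^\sharp$ extends $\tau$ to a homomorphism of function fields. It is bijective by symmetry, and this defines $\ph$.

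An isomorphism of schemes that induces $x\mapsto x'$ must carry $h$ to $h^\sharp$, so $\ph$ is unique. The bijection of Lemma \ref{lem:points} only depends on $\alpha$ up to inner automorphisms. The last claim follows by transport of structure.
\end{pro}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Absolute anabelian geometry of curves}\label{sec:main}

\subsection{Faithfulness}

\begin{lem}\label{lem:faithful}
Let $\tilde Y$ be the universal cover of a hyperbolic curve $Y/\Qb$. An automorphism of the scheme $\tilde Y$ that centralizes $\pi_1(Y)$ is trivial.
\end{lem}
\begin{pro}
Let $Y_F$ be a model over a number field. Then $\pi_1(Y_F)$ has finite index in the normalizer of $\pi_1(Y)$ in the automorphism group of $\tilde Y$. It meets the centralizer trivially, because $\pi_1(Y)$ has trivial centre and $\Gal_F\to\Out(\pi_1(Y))$ is injective by Matsumoto \cite{Ma} and Hoshi--Mochizuki \cite[Theorem C]{HM}. So the centralizer is finite. Its image in $\Gal_\bQ$ is normalized by $\Gal_F$, hence trivial. Its elements are therefore $\Qb$-linear. They descend to every cover $Z$ and act trivially on $\rH^1(Z^c,\bZ_\ell)$, hence trivially on $Z$ once the genus is at least $2$.
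\end{pro}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $k,k'$ be subfields of $\Qb$, and let $k$ have enough tame inertia. For all hyperbolic curves $X/k$ and $Y/k'$ the natural map
\[ \Isom(X,Y)\longrightarrow\Isom\big(\pi_1(X/k),\pi_1(Y/k')\big)/\Inn\pi_1(Y) \]
is bijective.
\end{thm}
\begin{pro}
Let $\alpha$ be an isomorphism of extensions. By Proposition \ref{prop:cusps} it preserves the cuspidal inertia groups. Let $Z\to\overline X$ be a Galois cover of genus at least $2$ that is ramified at all cusps. Let $Z'\to\overline Y$ be the corresponding cover, and identify the two Galois groups with a group $G$ through $\alpha$. We claim that there is a $G$-equivariant isomorphism of schemes $Z\to Z'$.

Over suitable finite extensions of $k$ and $k'$, the map $\alpha$ induces an isomorphism of extensions for the compactifications $Z^c$ and $Z'^c$. By Corollary \ref{cor:local}, the assumptions of Section \ref{sec:special} hold for these two curves at places $v,v'$, where $v$ can be taken above arbitrarily large primes $p$. By Lemma \ref{lem:samep} and Theorem \ref{thm:special}, the place $v'$ also lies above $p$, and there is a $G$-equivariant isomorphism of schemes $\ph$ between the reductions of $Z^c$ at $v$ and of $Z'^c$ at $v'$.

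Choose $\tau\in\Gal_\bQ$ that carries $v$ to $v'$ and induces the same isomorphism of residue fields as $\ph$. Then $\ph$ amounts to a linear isomorphism between the reductions at $v'$ of the conjugate curve $\tau Z^c$ and of $Z'^c$. The curve $Z^c$ has only finitely many conjugates. Outside a finite set of primes they and $Z'^c$ have smooth proper models whose schemes of isomorphisms are finite \'etale \cite[Theorem 1.11]{DM}. For $p$ outside this set, $\ph$ lifts uniquely to an isomorphism $\tau Z^c\to Z'^c$, which is $G$-equivariant by uniqueness. It respects the cusps, as these are the points with nontrivial stabilizer. This proves the claim.

An isomorphism of schemes $Z\to Z'$ consists of an element $\tau\in\Gal_\bQ$ and one of the finitely many linear isomorphisms $\tau Z\to Z'$. So the $G$-equivariant ones form a nonempty profinite set. As $Z$ varies, these sets form an inverse system. An element of the limit is an isomorphism of universal covers $\Psi:\tilde X\to\tilde Y$ with
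\[ \Psi\gamma\Psi^{-1}=\alpha(\gamma) \]
for all $\gamma\in\pig_1(X)$. For $\gamma\in\pi_1(X)$ both sides normalize $\pig_1(Y)$ and induce the same automorphism of it. By Lemma \ref{lem:faithful} the equation holds on all of $\pi_1(X)$. So $\Psi$ descends to an isomorphism $X\to Y$ that induces $\alpha$.

Two isomorphisms $X\to Y$ that induce the same class have lifts to $\tilde X$ that induce the same isomorphism of groups. These lifts agree by Lemma \ref{lem:faithful}.
\end{pro}

\subsection{Abstract profinite groups}

\begin{cor}\label{cor:abs}
Let $k\subset\Qb$ satisfy one of the following conditions.
\begin{enumerate}
\item[(i)] $k$ has enough tame inertia and some finite extension of $k$ is Hilbertian.
\item[(ii)] $k$ has enough tame inertia and is Galois over a number field.
\item[(iii)] $k$ is contained in the maximal abelian extension of a number field.
\end{enumerate}
Let $X/k$ be a hyperbolic curve, and let $Y$ be a hyperbolic curve over any subfield of $\Qb$. Then every isomorphism of profinite groups $\pi_1(X)\to\pi_1(Y)$ is induced, up to an inner automorphism, by a unique isomorphism of schemes $X\to Y$.
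\end{cor}
\begin{rmk}
Condition (iii) holds whenever $k\bQ^\ab/\bQ^\ab$ is finite. Condition (ii) holds for the maximal nilpotent extension of a number field.
\end{rmk}
\begin{pro}
Under (i) this follows from Lemma \ref{lem:geom} and Theorem \ref{thm:main}. Condition (ii) implies (i), because $k\ne\Qb$ and its proper finite extensions are Hilbertian by Weissauer's theorem \cite[Theorem 13.9.1]{FJ}. If $k\subset F^\ab$, then the finite extension $kF$ of $k$ satisfies (ii) by Lemma \ref{lem:examples}, so $k$ satisfies (i).
\end{pro}

\subsection{Isomorphisms over $\Gal_k$}

\begin{cor}\label{cor:rel}
Let $k\subset\Qb$ have enough tame inertia, and let $X,Y$ be hyperbolic curves over $k$. Every isomorphism $\pi_1(X)\to\pi_1(Y)$ over $\Gal_k$ is induced, up to conjugation by $\pig_1(Y)$, by a unique isomorphism of $k$-curves.
\end{cor}
\begin{pro}
The isomorphism $\Psi$ in the proof of Theorem \ref{thm:main} induces an element $\tau\in\Gal_\bQ$ that centralizes $\Gal_k$. Decomposition groups of distinct places intersect trivially. So $\tau$ fixes every place at which $\Gal_k$ contains an $\ell$-inertia group. There are at least two such places, hence $\tau=1$ and $\Psi$ is $\Qb$-linear. Uniqueness is part of Theorem \ref{thm:main}.
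\end{pro}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
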